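\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem*{theoremp}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecturep}{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sym}{\mathfrak{S}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title{Counterexamples to the coloured Tverberg conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
B\'ar\'any and Larman conjectured that any $d+1$ colour classes of $k$ points each in $\R^d$ can be split into $k$ colourful sets whose convex hulls intersect. This is known if $k$ or $k+1$ is prime. Sober\'on showed that for $k\ge3$ it fails if the convex combinations must have equal coefficients. We show that, with no condition on the coefficients, the conjecture is false in high dimension whenever $k$ and $k+1$ are both composite. This determines the values of $k$ for which it holds. For almost all $k$ we also find the exact size that $d+1$ colour classes must have in high dimension: it is $p-1$, where $p$ is the first prime after $k$.
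\end{abstract}

\section{Introduction}

The starting point of this paper is the following theorem on intersections of convex hulls.

\begin{theoremp}[Tverberg \cite{Tve}]
Every set of $(k-1)(d+1)+1$ points in $\R^d$ can be divided into $k$ parts whose convex hulls have a common point.
\end{theoremp}

Suppose that the points come in colour classes $F_1,\ldots,F_n$. A set is \emph{rainbow} if it has at most one point of each class, and \emph{colourful} if it has exactly one. A \emph{colourful $k$-partition} is a family of $k$ pairwise disjoint colourful sets. If each class has at least $k$ points, any $k$ disjoint rainbow sets extend to such a family. Following work of B\'ar\'any, F\"uredi and Lov\'asz \cite{BFL}, the next statement was proposed in 1992.

\begin{conjecturep}[B\'ar\'any and Larman \cite{BL}]
Any $d+1$ colour classes of $k$ points each in $\R^d$ have a colourful $k$-partition whose convex hulls intersect.
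\end{conjecturep}

The cases $d\le2$ and $k=2$, the latter due to Lov\'asz, are in \cite{BL}. Let $t(k,d)$ be the least size of the classes for which the conclusion holds, so that the conjecture reads $t(k,d)=k$. \v{Z}ivaljevi\'c and Vre\'cica \cite{ZV} proved that $t(k,d)$ is finite. The best upper bound comes from the following result.

\begin{theoremp}[Blagojevi\'c, Matschke and Ziegler \cite{BMZ}]
Let $p$ be prime. If $(p-1)(d+1)+1$ points in $\R^d$ are coloured so that no class has more than $p-1$ points, there are $p$ disjoint rainbow sets whose convex hulls intersect.
\end{theoremp}

It gives $t(k,d)\le p-1$ for every prime $p>k$, and so proves the conjecture when $k+1$ is prime. Sober\'on \cite{Sob26} recently proved the conjecture when $k$ is prime, and showed by a computer-assisted example that the theorem above fails if $p$ is replaced by $4$. The conjecture was left open for all other $k$, starting with $k=8$; see \cite{BB} for a recent account.

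A negative result was known under an additional hypothesis. Sober\'on \cite{Sob15} asked for the common point to be written with the same coefficients in all $k$ sets, and proved that $(k-1)d+1$ classes are then necessary and sufficient. In particular, $d+1$ classes are too few when $k\ge3$. We show that $d+1$ classes are still too few without equal coefficients, for every $k$ not covered by the two positive results.

\begin{theorem}\label{main}
Let $k\ge2$. The B\'ar\'any--Larman conjecture holds for $k$ in every dimension if and only if $k$ or $k+1$ is prime. If both are composite, there is a $d_0$ such that for every $d\ge d_0$ there are $d+\lfloor d/d_0\rfloor$ colour classes of $k$ points each in $\R^d$ with no colourful $k$-partition whose convex hulls intersect.
\end{theorem}

The ``if'' part is due to \cite{BMZ} and \cite{Sob26}. The rest follows from a result that allows larger classes. Define
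\[
\tau(k)=\min\Big\{\,q+\frac q\ell-2\ :\ q=\ell^a\ge k,\ \ell\text{ prime},\ a\ge1\Big\}.
\]
Note that a prime $q$ contributes $q-1$ to this minimum.

\begin{theorem}\label{general}
Let $k$ be composite. There is a $d_0$ such that for every $d\ge d_0$ there are $d+\lfloor d/d_0\rfloor$ colour classes of $\tau(k)-1$ points each in $\R^d$ with no $k$ disjoint rainbow sets whose convex hulls intersect.
\end{theorem}

This usually matches the upper bound above.

\begin{corollary}\label{exact}
Let $k$ be composite, $p$ the first prime after $k$, and $d$ sufficiently large. Then $\tau(k)\le t(k,d)\le p-1$. In particular, $t(k,d)=p-1$ if every prime power $q=\ell^a$ with $k\le q<p$ satisfies $p<q+q/\ell$.
\end{corollary}

For example, $t(8,d)=t(9,d)=10$ and $t(14,d)=t(15,d)=16$ for large $d$. The condition in the corollary can fail only if $[k,k+\sqrt k)$ contains no prime, and such $k$ have density zero \cite{Sel}. Since $\tau(k)\ge k$ for composite $k$, theorem \ref{general} also extends the conclusion of Sober\'on's example to every composite number.

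\begin{corollary}
The theorem of Blagojevi\'c, Matschke and Ziegler fails in all sufficiently high dimensions if $p$ is replaced by any composite number.
\end{corollary}

The construction rests on the fact that adding one colour and one dimension does not change the difference between their numbers. Such a pair can be used in two ways. In section \ref{prelim} it replaces a non-linear operation, which lets us work with continuous maps. In section \ref{proofs} it forces $k$ points with the same image to share information about their positions. With enough information they agree on a set of fewer than $2k$ candidates, and the equivariant maps of section \ref{equivariant} then tell them apart.

Imposing conditions through extra coordinates is the idea of the constraint method \cite{BFZ14}. The counterexamples to the topological Tverberg conjecture \cite{BFZ19} combine that method with \"Ozaydin's equivariant maps \cite{Oz} and the Whitney trick of Mabillard and Wagner \cite{MW}; we do not need a Whitney trick. Describing an unordered set by pooled values of many functions is familiar from permutation invariant neural networks \cite{Zah}.

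\section{Preliminaries}\label{prelim}

From now on $k$ is composite, $t=\tau(k)-1$ and $g=t-k+1$. There is a prime between $k$ and $3k/2$, by \cite{Nag} for $k\ge25$ and by inspection otherwise. Hence $k-1\le t\le 3k/2-2$, and so
\begin{equation}\label{range}
0\le g<k/2,\qquad t\le 2k-4.
\end{equation}

Let $C_n$ be the set of non-negative $n\times t$ arrays with at most one non-zero entry in each row. We call the rows \emph{colours} and the positions \emph{vertices}. We write $|x|$ for the $\ell_1$ norm and $u_+=\max(u,0)$. The set $K_n=\{x\in C_n:|x|=1\}$ is the join of $n$ copies of $[t]$. Two points of $C_n$ are \emph{disjoint} if their supports are. Disjoint points of $K_n$ are at distance $2$.

A map $f:C_n\to\R^h$ is \emph{good} if it is continuous, satisfies $f(\lambda x)=\lambda f(x)$ for $\lambda\ge0$, and pairwise disjoint points $x_1,\ldots,x_k$ have the same image only when they are all zero. The product of two good maps is good. By compactness, a continuous homogeneous map that is close enough on $K_n$ to a good map is also good.

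A good \emph{linear} map $C_n\to\R^h$ gives a configuration of the kind we want. The images of the vertices form $n$ classes of $t$ points, which are distinct after a small perturbation. If $k$ disjoint rainbow sets had a common point in their convex hulls, the coefficients would give $k$ disjoint points of $K_n$ with the same image.

For a first example, split the vertices of $C_1$ into two groups of at most $k-1$. Let $P(y)$ and $N(y)$ be the sums of the entries of $y$ in each group. Among any $k$ disjoint points, one has $P=0$ and one has $N=0$. Since $PN=0$ on $C_1$, the map $P-N:C_1\to\R$ is good.

\begin{lemma}\label{linear}
If there is a good map $f:C_n\to\R^h$, then for some $s$ there is a good linear map $C_{n+s}\to\R^{h+s}$.
\end{lemma}

\begin{proof}
Call $u:C_n\to\R$ \emph{local} if there are vertices $v,w$ such that $u(x)>0$ implies $x_v>0$, and $u(x)<0$ implies $x_w>0$. Let $\mathcal L$ be the smallest vector space of functions that contains the coordinates, and contains $u_+$ for every local $u\in\mathcal L$. Its elements are continuous and homogeneous.

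We first show that $\mathcal L$ is dense in the continuous functions on $K_n$. Let $\mathcal L_v$ consist of the elements of $\mathcal L$ that vanish wherever $x_v=0$. They are local, so $\mathcal L_v$ is a vector lattice. For every $M>0$ and every vertex $w$ it contains
\[
\min(Mx_v,x_w)=Mx_v-(Mx_v-x_w)_+ .
\]
Let $\phi$ be continuous on $K_n$ and zero wherever $x_v=0$. Given two points of $K_n$, take a linear function $\sum c_wx_w$ that agrees with $\phi$ at both. For large $M$, so does $\sum c_w\min(Mx_v,x_w)$. By the lattice form of the Stone--Weierstrass theorem, $\phi$ is in the closure of $\mathcal L_v$. Any continuous $\phi$ equals $\sum_v x_v\phi$ on $K_n$, so density follows.

We may therefore assume that the coordinates of $f$ are in $\mathcal L$. Then there are local functions $u_1,\ldots,u_s$ such that each $u_j$ is a linear combination of the $x_v$ and the $(u_i)_+$ with $i<j$, and each coordinate of $f$ is a linear combination of the $x_v$ and all the $(u_i)_+$. Add $s$ colours with variables $y_1,\ldots,y_s\in C_1$. By \eqref{range} we can define $P$ and $N$ using two groups of at most $k-2$ vertices. Replacing each $(u_i)_+$ by $P(y_i)$ turns $u_j$ and $f$ into linear maps $\bar u_j$ and $\bar f$. Consider the linear map with components
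\[
\bar f\qquad\text{and}\qquad \bar u_j-P(y_j)+N(y_j)\quad(j=1,\ldots,s).
\]

Suppose that $k$ disjoint points have the same image. We claim that $P(y_j)=(u_j)_+$ and $N(y_j)=(-u_j)_+$ at these points. If this holds for smaller indices, then $\bar u_j=u_j$ at these points, so $u_j-P(y_j)+N(y_j)$ takes a common value $\theta$. As $u_j$ is local, at least $k-1$ of the points have $u_j\ge0$. If $\theta<0$ they all have $P(y_j)>0$, which needs $k-1$ vertices in one group. Thus $\theta\ge0$, and symmetrically $\theta\le0$. Since $PN=0$, the claim follows.

Hence $\bar f=f$ at the $k$ points. As $f$ is good they all have $x=0$, and then the claim gives $y_j=0$ for every $j$.
\end{proof}

\section{Equivariant maps}\label{equivariant}

The symmetric group $\Sym_j$ acts on $W_j=\{w\in\R^j:\sum w_i=0\}$. We regard the direct sum $W_j^c$ as the space of $j$-tuples of vectors in $\R^c$ with sum zero. We will use the standard fact that a compact metric space with a free action of a finite group $G$ maps equivariantly to some join $G^{*L}$, and hence to any contractible $G$-space.

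We also use a theorem of Leary and Nucinkis \cite{LN} (see also \cite[Theorem 2.1]{HY}): \emph{every finite group $G$ has a finite-dimensional contractible $G$-CW complex whose stabilisers have prime power order.} Part (i) of the next lemma is known, with a sharper constant, from \cite{AKS}.

\begin{lemma}\label{bounded}
There is a $D=D(k)$ with the following property. If $k\le j<2k$ and $Z$ is a compact metric space with a free action of $\Sym_j$, there is an equivariant map $Z\to W_j^D$ whose zero set $Z_0$ satisfies:
\begin{itemize}
\item[(i)] $Z_0$ is empty unless $j$ is a prime power;
\item[(ii)] for $k\le i<j$ there is an $(\Sym_i\times\Sym_{j-i})$-equivariant map $Z_0\to W_i^D\setminus\{0\}$, where $\Sym_{j-i}$ acts trivially on the target.
\end{itemize}
\end{lemma}

\begin{proof}
Let a finite group $H$ act on $[i]$, and let $Y$ be an $H$-CW complex of dimension less than $D$. We claim that there is an equivariant map $Y\to W_i^D$ that vanishes only at points whose stabiliser is transitive on $[i]$. For each $r<D$ we define one component $Y\to W_i$. It is zero on the $(r-1)$-skeleton. On one open $r$-cell from each orbit it is a positive bump function times a vector fixed by the stabiliser, and we choose this vector non-zero if the stabiliser is intransitive. It extends equivariantly to the higher cells because the fixed subspaces of $W_i$ are contractible. This proves the claim.

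Let $Y$ be a Leary--Nucinkis complex for $\Sym_j$, with $D$ larger than its dimension for all $j<2k$. Compose an equivariant map $Z\to Y$ with the map $Y\to W_j^D$ of the claim. If the latter vanishes at $y$, the stabiliser of $y$ is a transitive $\ell$-group for some prime $\ell$, so $j$ is a power of $\ell$. This gives (i). If $k\le i<j$, then $j/2<i<j$, so $i$ is not a power of $\ell$. Hence the stabiliser of $y$ in $H=\Sym_i\times\Sym_{j-i}$ is intransitive on $[i]$, and the claim for $H$ gives (ii).
\end{proof}

Prime powers need a different argument. Let $q=\ell^a$ with $a\ge2$, and put $b=q/\ell$. Take a set $R=R^+\sqcup R^-$ with $|R^+|=b-2$ and $|R^-|=q-1$. Let $\Delta$ be the chessboard complex on $[q]\times R$, whose faces are the partial injections from $[q]$ to $R$. Let $w_i\in W_q$ be the orthogonal projection of the $i$-th unit vector. Define an $\Sym_q$-equivariant map $\pi:\Delta\to W_q$, affine on faces, by $\pi(i,r)=\pm w_i$ for $r\in R^\pm$.

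\begin{lemma}\label{degree}
The map $\pi$ has no zeros, and $\pi:\Delta\to W_q\setminus\{0\}$ induces the zero map on $\tilde H_{q-2}(\,\cdot\,;\F_\ell)$.
\end{lemma}

\begin{proof}
Let $\Lambda\supset\Delta$ be the complex of all partial functions from $[q]$ to $R$ that send at most $b-2$ elements to $R^+$. Extend $\pi$ to $\Lambda$ by the same rule. At a zero, the $q$ signed weights are equal. They cannot all be positive, so the zeros are the barycentres of the facets $\phi:[q]\to R^-$. None of these is injective, so $\pi$ has no zeros on $\Delta$.

Fix $r_0\in R^-$, and list the facets of $\Lambda$ in increasing order of the number of values different from $r_0$. This is a shelling, since changing a value to $r_0$ gives an earlier facet. As $\dim\Lambda=q-1$, any $(q-2)$-cycle $z$ of $\Delta$ over $\F_\ell$ can be written as $z=\partial\nu$ with $\nu$ a chain of $\Lambda$. Orient all simplices by the order of $[q]$, and view $\nu$ as a function on the maps $\phi:[q]\to R$ that is zero outside $\Lambda$. All facets $\phi:[q]\to R^-$ are mapped by $\pi$ in the same way onto a simplex around the origin. So we must show that
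\begin{equation}\label{goal}
\sum_{\phi:[q]\to R^-}\nu(\phi)=0 .
\end{equation}

If $J$ is a proper subset of $[q]$ and $\sigma:J\to R$ is not injective, then
\begin{equation}\label{marginal}
\sum_{\phi\supset\sigma}\nu(\phi)=0 .
\end{equation}
For $|J|=q-1$ this sum is, up to sign, the coefficient of $\sigma$ in $z$. The case of smaller $J$ follows by summing over extensions of $\sigma$.

Now let $\sigma:J\to R^-$ be non-injective with $|J|\le q-b+1$. By inclusion and exclusion,
\begin{equation}\label{negative}
\sum_{\substack{\phi\supset\sigma\\ \phi([q])\subset R^-}}\nu(\phi)
=\sum_{\substack{I\subset[q]\setminus J\\ |I|\le b-2}}(-1)^{|I|}\sum_{\substack{\phi\supset\sigma\\ \phi(I)\subset R^+}}\nu(\phi)=0 .
\end{equation}
Here larger sets $I$ do not contribute by the definition of $\Lambda$. The inner sums vanish by \eqref{marginal}, because $|I\cup J|\le q-1$.

Finally, let $J_0=\{2b,\ldots,q\}$ and fix any $\sigma_0:J_0\to R^-$. Choose $S\subset R^-$ of size $b-1$ disjoint from the image of $\sigma_0$. For $\phi:[q]\to R^-$ extending $\sigma_0$, call a $b$-element set $I\subset[2b-1]$ \emph{uniform} if $\phi(I)\subset S$ or $\phi(I)\cap S=\emptyset$. If $\phi$ sends $r$ elements of $[2b-1]$ to $S$, the number of uniform sets is
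\[
\binom rb+\binom{2b-1-r}b\equiv1\pmod\ell
\]
by Lucas' theorem, since one upper entry lies in $[b,2b)$ and the other is less than $b$.

If $I$ is uniform, then $\phi$ is not injective on $I\cup J_0$. Indeed, either $b$ elements go to $S$, or all $q-b+1$ elements go to $R^-\setminus S$, which has size $q-b$. Thus, for each fixed $I$, the sum of $\nu(\phi)$ over the $\phi$ for which $I$ is uniform vanishes by \eqref{negative}. Summing over $I$, and then over $\sigma_0$, gives \eqref{goal}.
\end{proof}

Let $K_m^{(q)}$ be the space of $q$-tuples of pairwise disjoint points of $K_m$. It is a finite cell complex with a free action of $\Sym_q$. Blagojevi\'c, Matschke and Ziegler \cite{BMZ} observed that the obstruction in their proof vanishes for composite numbers because of the divisibility of a degree. The next lemma turns such divisibility into an unbounded saving in dimension. This is where the definition of $\tau(k)$ is used.

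\begin{lemma}\label{saving}
Let $q\ge k$ be a prime power and $c_0\ge0$ an integer. For all large $m$ there is an equivariant map $K_m^{(q)}\to W_q^{m-c_0}\setminus\{0\}$.
\end{lemma}

\begin{proof}
If $q$ is prime, then $t\le q-2$ and $\dim K_m^{(q)}\le(q-2)m$. For large $m$ this is less than $\dim W_q^{m-c_0}$, so the map can be built cell by cell.

Now let $q=\ell^a$ with $a\ge2$, and write $G=\Sym_q$ and $W=W_q$. Since $t\le q+b-3=|R|$, we may assume $[t]\subset R$. There is an equivariant map $K_m^{(q)}\to\Delta^{*m}$: the vertex $(i,r)$ of the $j$-th copy of $\Delta$ receives $1/q$ times the entry $(j,r)$ of $x_i$.

We work with $G$-equivariant stable maps \cite{LMS}. For a finite $G$-complex $X$, let $\iota:S^0\to\tilde X$ be the cofibre of $X_+\to S^0$. This construction takes joins to smash products. For the unit sphere $X=S(W^c)$ it gives the Euler class $e^c:S^0\to S^{W^c}$. Say that $X$ \emph{kills} $e^c$ if $e^c$ factors stably through $\iota$, or equivalently if it vanishes on $X_+$. The property passes to any complex that maps equivariantly to $X$, and the exponents add under joins. Both $S(W)$ and $\Delta$ kill $e$, the latter through the map $\tilde\pi:\tilde\Delta\to S^W$ induced by $\pi$.

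\medskip\noindent\emph{Step 1: $\Delta^{*n}*G$ kills $e^n$ for some $n$.}
Let $M_n$ be the group of non-equivariant stable maps $\tilde\Delta^{\wedge n}\to S^{W^n}$. The smash product makes $M=\bigoplus M_n$ a ring, on which $G$ acts by conjugation. Let $u\in M_1$ be the class of $\tilde\pi$. It is invariant.

We have $S^W=S^{q-1}$ and $\dim\tilde\Delta\le q$. So the Hurewicz map $M_1\to\tilde H^{q-1}(\tilde\Delta;\Z)$ is onto, and every element of its kernel factors through the Hopf map $\eta:S^q\to S^{q-1}$. By lemma \ref{degree} the image of $u$ is divisible by $\ell$. Thus $u$ is a multiple of $\ell$ plus a multiple of $\eta$. As $\eta^4=0$, we get $u^4\in\ell M$.

Write $q!=\ell^s h$ with $\ell\nmid h$, and $u^{4s}=\ell^s v$. The element $w=u^{4s}v$ is invariant, because for $\gamma\in G$
\[
\gamma w-w=\ell^s v(\gamma v-v)=v(\gamma u^{4s}-u^{4s})=0 .
\]
Put $n=8s$, so that $u^n=\ell^s w$. Consider two equivariant stable maps $\tilde\Delta^{\wedge n}\to S^{W^n}$, obtained by transfer from the trivial group and from $\Sym_{q-1}$:
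\[
T_1=\tr_1^G(w),\qquad T_2=\tr_{\Sym_{q-1}}^G(\tilde\pi^{\wedge n}).
\]
Their underlying classes are $q!\,w=hu^n$ and $qu^n$. We have $T_1\iota=0$, since $w\iota$ is a non-equivariant map from $S^0$ to a sphere of positive dimension. We have $T_2\iota=0$, since $\Sym_{q-1}$ fixes a non-zero vector of $W$ and so $e^n$ restricts to zero on this subgroup.

Choose integers with $\alpha h+\beta q=1$, and let $T=\tilde\pi^{\wedge n}-\alpha T_1-\beta T_2$. Then $T\iota=e^n$, and $T$ is non-equivariantly null. The second fact says that $T$ vanishes on $\tilde\Delta^{\wedge n}\wedge G_+$. So $T$ extends to $\tilde\Delta^{\wedge n}\wedge\tilde G$, which proves the step.

\medskip\noindent\emph{Step 2: $\Delta^{*m}$ kills $e^{m-c_0}$ for large $m$.}
Map $\Delta^{*(c_0+1)}$ to $W$ by sending each vertex $(i,r)$ to $w_i$. At a zero of this map every $i\in[q]$ has positive weight, so $G$ acts freely on a compact invariant neighbourhood of the zeros. That neighbourhood maps to some $G^{*L}$. A partition of unity then gives an equivariant map $\Delta^{*(c_0+1)}\to S(W)*G^{*L}$. For $m\ge nL+c_0+1$ we obtain
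\[
\Delta^{*m}\longrightarrow(\Delta^{*n}*G)^{*L}*S(W)*\Delta^{*(m-nL-c_0-1)},
\]
and the target kills $e^{m-c_0}$.

\medskip\noindent\emph{Step 3: the unstable map.}
It follows that $K_m^{(q)}$ kills $e^{m-c_0}$. As the action is free, this says that the vector bundle over $K_m^{(q)}/G$ with fibre $W^{m-c_0}$ has zero stable cohomotopy Euler class. A bundle of rank $r$ over a finite complex of dimension less than $2(r-1)$ has a nowhere zero section if this class vanishes. This is the fibrewise Freudenthal theorem; see \cite[Part II, Section 4]{CJ}. Here the rank is $(q-1)(m-c_0)$ and the dimension is at most $q(m-1)$. Since $q\ge4$, the condition holds for large $m$. The section is the map we want.
\end{proof}

\section{Proofs of theorems \ref{main} and \ref{general}}\label{proofs}

Let $D$ be as in lemma \ref{bounded}. Fix $m$ so large that $c=m-3-k(k+1)D$ is positive and lemma \ref{saving} gives equivariant maps $K_m^{(q)}\to W_q^c\setminus\{0\}$ for all prime powers $q\in[k,2k)$. Write $K=K_m$.

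A \emph{family} over a compact metric space $B$ is a compact set $E\subset B\times K$ each of whose fibres consists of pairwise disjoint points. A continuous map $\Psi$ on $E$ is \emph{separating} if it is not constant on any $k$ points of one fibre.

\begin{lemma}\label{separate}
Every family whose fibres have fewer than $2k$ points has a separating map to $\R^{m-3}$.
\end{lemma}

\begin{proof}
Let $E^{(j)}$ be the space of ordered $j$-tuples of distinct points in a common fibre. It is compact, since distinct points of a fibre are at distance $2$, and $\Sym_j$ acts freely on it. For a continuous $\Psi:E\to\R^h$, let $E|\Psi$ be the family over $B\times\Psi(E)$ whose fibres are the level sets of $\Psi$ in the fibres of $E$. It is homeomorphic to $E$, and $(E|\Psi)^{(j)}$ is a closed subset of $E^{(j)}$. We make two observations about families whose fibres have at most $j$ points.

\begin{itemize}
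\item[(a)] An equivariant map $\psi:E^{(j)}\to W_j^h$ gives a map $\Psi:E\to\R^h$ with $(E|\Psi)^{(j)}=\psi^{-1}(0)$. On the compact union of the $j$-point fibres, give the $i$-th point of a tuple the $i$-th component of $\psi$. This is well defined by equivariance, and it is continuous. Extend it by Tietze's theorem.
\item[(b)] If there are equivariant maps $E^{(i)}\to W_i^D\setminus\{0\}$ for all $i\in[k,j]$, then $E$ has a separating map to $\R^{(j-k+1)D}$. To see this, apply (a) for $i=j,j-1,\ldots,k$ in turn.
\end{itemize}

We prove by induction on $j\in[k-1,2k-1]$ that a family whose fibres have at most $j$ points has a separating map to $\R^c\times\R^{(j-k+1)(k+1)D}$. The case $j=2k-1$ is the lemma, and the case $j=k-1$ is trivial. The point is that the first $c$ coordinates are shared by all values of $j$.

Let $j\ge k$. Apply lemma \ref{bounded} to $E^{(j)}$, take the map $\Psi$ given by (a), and replace $E$ by $E|\Psi$. This uses $D$ coordinates, and now $E^{(j)}$ has properties (i) and (ii) of $Z_0$. Let $B_0\subset B$ be the closed set over which the fibres have $j$ points. If it is empty, we are done by induction. Otherwise $j$ is a prime power.

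For $k\le i<j$, the part of $E^{(i)}$ over $B_0$ is $E^{(j)}/\Sym_{j-i}$. By (ii) it maps equivariantly to $W_i^D\setminus\{0\}$. Extend this map to an equivariant map $E^{(i)}\to W_i^D$, by Tietze's theorem and averaging. By compactness there is an open set $U\supset B_0$ such that none of these extensions vanishes over $\overline U$.

Over $B\setminus U$ the fibres have fewer than $j$ points. Induction gives a separating map $(\Psi_1,\Psi_2)$ there, with $\Psi_1$ taking values in $\R^c$. Over $B_0$, apply (a) to the composition $E^{(j)}\to K_m^{(j)}\to W_j^c\setminus\{0\}$. This defines $\Psi_1$ over $B_0$ so that it is non-constant on each fibre. Since $B_0$ and $B\setminus U$ are disjoint closed sets, $\Psi_1$ and $\Psi_2$ extend continuously to $E$.

All fibres of $E|\Psi_1$ have fewer than $j$ points. By (b) and the choice of $U$, its part over $\overline U$ has a separating map $\Psi_3$ to $\R^{kD}$. Extend $\Psi_3$ to $E$. Then $(\Psi_1,\Psi_2,\Psi_3)$ is separating over both $B\setminus U$ and $\overline U$. This step added $D+kD$ coordinates, as required.
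\end{proof}

Let $\varepsilon=1/(10m)$, and let $\mathcal X$ be the compact space of sets of $k$ pairwise disjoint points of $K$. Choose $X_1,\ldots,X_s\in\mathcal X$ so that for each $X\in\mathcal X$ there is an $\alpha$ with $\dist(x,X_\alpha)<\varepsilon$ for all $x\in X$. Let $\Sigma$ be the simplex of probability vectors $\rho=(\rho_1,\ldots,\rho_s)$. We say that $\rho$ \emph{describes} $X\in\mathcal X$ if, whenever $\rho_\alpha>0$, at least $k-g$ points of $X$ are within $\varepsilon$ of $X_\alpha$.

\begin{lemma}\label{describe}
There is a continuous map $\Phi:\Sigma\times K\to\R^{m-2}$ such that $\Phi(\rho,\cdot)$ is non-constant on every $X$ described by $\rho$.
\end{lemma}

\begin{proof}
Let $\chi:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The first coordinate of $\Phi$ will be
\[
\mu(\rho,x)=\sum_\alpha\rho_\alpha\,\chi\big(\dist(x,X_\alpha)/\varepsilon\big).
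\]
If $\rho$ describes $X$, then $\sum_{x\in X}\mu(\rho,x)\ge k-g$. So if $\mu(\rho,\cdot)$ is constant on $X$, its value is at least $\kappa=(k-g)/k$. By \eqref{range}, $\kappa>1/2$.

Fix $\rho$, and call $x$ \emph{heavy} if $\mu(\rho,x)>1/2$. For any two heavy points $x,x'$ some $\alpha$ contributes to both sums. Thus
\begin{equation}\label{witness}
|x-y|<2\varepsilon\quad\text{and}\quad|x'-y'|<2\varepsilon\qquad\text{for some $\alpha$ and some }y,y'\in X_\alpha .
\end{equation}
If $y=y'$, then $|x-x'|<4\varepsilon$. Otherwise $y$ and $y'$ are disjoint and $|x-x'|>2-4\varepsilon$. So the heavy points fall into \emph{clusters} of diameter at most $4\varepsilon$, at distance at least $2-4\varepsilon$ from each other.

We now replace each cluster by one point. For each vertex $v$ define the continuous function
\[
z_v(\rho,x)=\max_{x'\in K}\ \chi(2|x-x'|)\,\big(\mu(\rho,x')-\tfrac12\big)_+\,(x'_v-2\varepsilon)_+ .
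\]
For heavy $x$, only points $x'$ in the cluster of $x$ contribute, and for them the first factor is $1$. So the array $z=(z_v)$ depends only on the cluster. It is non-zero, because some entry of $x$ is at least $1/m>2\varepsilon$.

In \eqref{witness}, $x_v>2\varepsilon$ implies $y_v>0$, and likewise for $x'$ and $y'$. Applied to two points of one cluster, this shows that any two vertices in the support of $z$ lie in the support of a single point of $K$. Hence $\bar z=z/|z|$ is in $K$. Applied to points of different clusters, it shows that their points $\bar z$ are disjoint.

Therefore
\[
E=\{(\rho,\bar z(\rho,x)):\mu(\rho,x)\ge\kappa\}
\]
is a family over $\Sigma$. To bound its fibres, take points with $\mu(\rho,\cdot)\ge\kappa$ from $j$ different clusters. For each $\alpha$, at most $k$ of them are within $2\varepsilon$ of $X_\alpha$. So $j\kappa\le k$, and $j<2k$.

Let $\Psi:E\to\R^{m-3}$ be given by lemma \ref{separate}. Extend $\Psi(\rho,\bar z(\rho,x))$ from the compact set $\{\mu\ge\kappa\}$ to $\Sigma\times K$, and use it for the remaining coordinates of $\Phi$. Suppose that $\rho$ describes $X$ and $\Phi(\rho,\cdot)$ is constant on $X$. Then $\mu\ge\kappa$ on $X$. The points of $X$ are at distance $2$, so they lie in different clusters. They give $k$ points of one fibre of $E$ on which $\Psi$ is constant, a contradiction.
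\end{proof}

\begin{proof}[Proof of theorem \ref{general}]
Write the points of $C_{m+s}$ as $(x,y_1,\ldots,y_s)$ with $x\in C_m$ and $y_\alpha\in C_1$. Let $P$ be the sum of the first $g$ entries of a point of $C_1$, and $N$ the sum of the other $k-1$. Define
\[
\theta_\alpha=|x|\Big(\varepsilon-\dist\big(x/|x|,X_\alpha\big)\Big)+P(y_\alpha)-N(y_\alpha),
\]
where the first term is $0$ if $x=0$. Let $\theta=(\theta_1,\ldots,\theta_s)$, and let $\theta_+$ be the vector of positive parts. Consider
\[
f=\left(|x|,\ \theta,\ \min(|x|,|\theta_+|)\,\Phi\Big(\frac{\theta_+}{|\theta_+|},\frac x{|x|}\Big)\right)\in\R\times\R^s\times\R^{m-2},
\]
where the last component is $0$ if the minimum is. Since $\Phi$ is bounded, $f$ is continuous. It is clearly homogeneous.

We show that $f$ is good. Take $k$ disjoint points with the same image, and let $x_1,\ldots,x_k$ be their components in $C_m$. These have the same norm. If it is zero, all the $y_\alpha$ vanish too, because $P-N$ is good. Otherwise we scale so that $X=\{x_1,\ldots,x_k\}\in\mathcal X$. The vector $\theta$ is the same for the $k$ points.

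For each $\alpha$, one of the $k$ points has $N(y_\alpha)=0$. Hence
\[
\theta_\alpha\ge\varepsilon-\max_i\dist(x_i,X_\alpha).
\]
By the choice of $X_1,\ldots,X_s$, the right-hand side is positive for some $\alpha$, so $\theta_+\neq0$. On the other hand, if $\theta_\alpha>0$, then every point with $\dist(x_i,X_\alpha)\ge\varepsilon$ has $P(y_\alpha)>0$, and there are at most $g$ such points. Thus $\theta_+/|\theta_+|$ describes $X$. By lemma \ref{describe}, the last component of $f$ is not the same for the $k$ points, a contradiction.

So $f:C_{m+s}\to\R^{m+s-1}$ is good. By lemma \ref{linear} there is a good linear map $C_{d_0+1}\to\R^{d_0}$ for some $d_0$. Given $d\ge d_0$, write $d=jd_0+r$ with $0\le r<d_0$. The product of $j$ copies of this map and $r$ copies of $P-N$ is a good linear map $C_{d+j}\to\R^d$. As noted in section \ref{prelim}, it gives the required colour classes.
\end{proof}

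\begin{proof}[Proof of theorem \ref{main}]
If $k$ or $k+1$ is prime, the conjecture holds by \cite{Sob26} and \cite{BMZ}. Suppose that both are composite, so $k\ge8$. Let $q=\ell^a\ge k$. If $q=k$ then $q/\ell\ge3$, if $q=k+1$ then $q/\ell\ge2$, and otherwise $q\ge k+2$. In each case $q+q/\ell-2\ge k+1$. Hence $\tau(k)-1\ge k$, and we may keep $k$ points from each class in theorem \ref{general}. Any $d+1$ of these classes contradict the conjecture.
\end{proof}

\section{Remarks on the proof}

The construction stops at the known positive cases for a single reason. Lemma \ref{saving} needs $t\le p-2$ for every prime $p\ge k$, and for $t=k$ this excludes exactly $p=k$ and $p=k+1$. The proof gives no explicit value of $d_0$, and the conjecture remains open in low dimensions, beginning with $k=8$, $d=3$.

B\'ar\'any and Larman originally asked how many points in $\R^d$, coloured with $d+1$ colours each used at least $k$ times, guarantee a colourful $k$-partition with intersecting convex hulls. Outside the known cases of the conjecture, it was open whether any finite number suffices \cite{BB}. If $k$ and $k+1$ are composite and $d\ge2d_0+2$, none does. To see this, take $d$ classes of $k$ points coming from a good linear map to $\R^{d-2}$. Add one class with any number of points on distinct rays from the origin of the orthogonal plane. Projecting to this plane shows that the new points get coefficient zero in any common point of the convex hulls. Projecting to $\R^{d-2}$ then shows the same for the old points.

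Two quantitative questions remain. The first is the value of $t(k,d)$ for large $d$ when the bounds of corollary \ref{exact} differ. This can only happen if some interval $(q,q+q/\ell)$, with $q=\ell^a$ and $a\ge2$, contains no prime. We know of no such $q$, but ruling out $a=2$ is a case of Oppermann's conjecture.

The second concerns the least number $n(k,d)$ of classes of $k$ points that guarantees the conclusion of the conjecture. Its analogue with equal coefficients is $(k-1)d+1$ \cite{Sob15}. If $k$ and $k+1$ are composite and $p$ is the next prime, theorem \ref{main} and \cite{BMZ} give
\[
d+\Big\lfloor\frac d{d_0}\Big\rfloor<n(k,d)\le\Big\lceil\frac{(p-1)(d+1)+1}k\Big\rceil\qquad(d\ge d_0).
\]
We have not determined the asymptotic value of $n(k,d)/d$. Theorem \ref{main} also disproves the case of tolerance zero in the coloured Tverberg conjecture with tolerance from \cite{Sob15}, but it says nothing about positive tolerance.

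\end{document}
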